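\documentclass[11pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=1in,top=1in,right=1in]{geometry}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}

\title{On the Erd\H os--Szekeres problem in all dimensions\\ and for oriented matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that an acyclic oriented matroid of rank $d+1$, with at most $\ell$ elements on any hyperplane, has $n$ elements in convex position as soon as it has $\ell\cdot 2^{Cd^4x\log^4(2dx)}$ elements, where $x=n^{1/(d-1)}$ and $C$ is an absolute constant. For fixed $d$, the exponent $1/(d-1)$ and the linear dependence on $\ell$ are best possible. For the number $ES_d(n)$ of points in general position in $\R^d$ that force $n$ points in convex position, this gives $\log\log ES_d(n)=\frac{\log n}{d-1}+O(\log\log n)$, uniformly in the dimension.
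\end{abstract}

\section{Introduction}

Let $ES_d(n)$ be the least $N$ such that among any $N$ points in general position\footnote{Any $d+1$ or fewer of the points are affinely independent.} in $\R^d$, some $n$ are the vertices of a convex polytope. Erd\H os and Szekeres \cite{es,es2} showed that $ES_2(n)$ is finite and at least $2^{n-2}+1$, and they conjectured that equality holds. Suk \cite{suk} proved that $ES_2(n)=2^{n+o(n)}$. His error term was reduced by Holmsen, Mojarrad, Pach and Tardos \cite{hmpt}, and then to $O(n^{1/3})$ by Hu, Shao and Shen \cite{hss}.

Much less is known for $d\geq 3$. A generic projection shows that $ES_d(n)\leq ES_{d-1}(n)$. K\'arolyi and Valtr \cite{kv} constructed, for every $i\geq 1$, a set of $2^i$ points in general position in $\R^d$ with at most $2i^{d-1}$ points in convex position, so
\begin{equation}\label{kvbound}
\log ES_d(n)\geq (n/2)^{1/(d-1)}-1 .
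\end{equation}
F\"uredi conjectured that this is the right order of magnitude for fixed $d$ (see \cite[Section 3.1]{matousek}). Pohoata and Zakharov \cite{pz} obtained the first subexponential upper bound. It has the form $2^{O(n/\log_{(5)}n)}$ for every $d\geq 3$, where $\log_{(5)}$ is the five times iterated logarithm.

Suk's theorem has been extended in two directions. It holds for pseudoconfigurations of points, that is, for uniform acyclic oriented matroids of rank $3$ \cite{hmpt}. Contracting a vertex, as in \cite{karolyi}, carries this exponential bound to higher rank. We are not aware of a subexponential bound in any fixed rank; the proof in \cite{pz} depends on the ham sandwich theorem. One can also relax general position. Conlon, Fox, He, Mubayi, Suk and Verstra\"ete \cite{bigline} showed that $\ell^2\cdot 2^{n+o(n)}$ points in the plane, at most $\ell$ of them collinear, contain a convex $n$-gon. Furukawa \cite{furukawa} considered the same question in $\R^d$.

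Our result covers all dimensions and both extensions.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $\ell\geq d\geq 2$ and $n\geq 3$, and put $x=n^{1/(d-1)}$. Every simple acyclic oriented matroid of rank $d+1$ with at least
$$\ell\cdot 2^{Cd^4x\log^4(2dx)}$$
elements, at most $\ell$ of them on any hyperplane, has $n$ elements in convex position. In particular, so does every set of this many points in $\R^d$ with at most $\ell$ on a hyperplane.
\end{theorem}

\begin{corollary}\label{cor}
\textup{(a)} For fixed $d\geq2$, the least number of elements that forces the conclusion of Theorem~\ref{main} is $\ell\cdot 2^{n^{1/(d-1)+o(1)}}$ as $n\to\infty$, uniformly in $\ell\geq d$. This holds both for oriented matroids and for point sets.

\textup{(b)} For all $d\geq 2$ and $n\geq 4$, with an absolute implied constant,
$$\log\log ES_d(n)=\frac{\log n}{d-1}+O(\log\log n).$$
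Hence $ES_d(n)$ is quasi-polynomial in $n$ if and only if $d=\Omega(\log n/\log\log n)$.
\end{corollary}

Theorem~\ref{main} falls short of F\"uredi's conjecture by a factor $\log^4 n$ in the exponent. For $d=2$ and general position it is weaker than the known bounds, so it makes no progress on the planar conjecture.

As in \cite{suk,pz}, the convex set is assembled from pieces lying in well separated clusters. We select the pieces by a random branching process and estimate their number by an entropy argument. The dimension enters only through the Borsuk--Ulam theorem and two bounds on VC-dimension. Throughout, $\log$ means $\log_2$.

\section{Notation and tools}

Let $P$ be the ground set of a simple acyclic oriented matroid of rank $d+1$, and call its elements \emph{points}. A \emph{hyperplane} is a nonzero covector $h\colon P\to\{-1,0,1\}$. It \emph{contains} $y$ if $h(y)=0$, and $y$ is \emph{below} $h$ if $h(y)<0$. For points in $\R^d$, the hyperplanes are just the sign patterns of nonzero affine functions. A set $Q\subset P$ is in \emph{convex position} if each of its points lies on a hyperplane that has all other points of $Q$ below it.

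By the theorem of Folkman and Lawrence \cite{fl}, the hyperplanes are the cells of a centrally symmetric arrangement of pseudospheres in $S^d$, with one pseudosphere for each point. We use the following standard facts \cite[Chapters 4 and 5]{om}.
\begin{itemize}
\item A nonempty intersection of one or more open sides of pseudospheres is contractible.
\item The pseudosphere of a point $a$ is homeomorphic to $S^{d-1}$. It is covered by the closed cells of the hyperplanes that contain $a$ and no other point. If two of these closed cells meet, the points at which the two hyperplanes differ all lie on one hyperplane.
\item Since the matroid is acyclic, replacing every zero of a hyperplane by $1$ gives a hyperplane.
\end{itemize}

The second half of our first lemma follows an argument of Chase, Chornomaz, Hanneke, Moran and Yehudayoff \cite{dual}.

\begin{lemma}\label{vc}
The sets $\{y: h(y)<0\}$, where $h$ is a hyperplane, form a system of VC-dimension at most $d+1$. The sets $\{h:h(y)<0\}$, where $y$ is a point, form a system of VC-dimension at most $d+2$.
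\end{lemma}

\begin{proof}
By the third fact, it is enough to consider hyperplanes without zeros. Any $d+2$ points contain a signed circuit, and no hyperplane agrees with a circuit on all of its support. This proves the first claim.

For the second, suppose that $h_1,\ldots,h_{d+3}$ are shattered. For each $J\subset[d+3]$ choose a point $y_J$ that is below $h_i$ exactly when $i\in J$. For nonempty $I\subset[d+3]$, let $Z_I\subset S^d$ be the intersection of the open negative sides of the $y_J$ with $J\supset I$ and the open positive sides of the $y_J$ with $J\cap I=\emptyset$. It contains the cell of $h_i$ for every $i\in I$, so it is contractible. Moreover $Z_I\subset Z_{I'}$ if $I\subset I'$, and $Z_I\cap Z_{I'}=\emptyset$ if $I\cap I'=\emptyset$. Extending one face at a time, we get a continuous map from the $(d+2)$-simplex to $S^d\subset\R^{d+1}$ that sends each face $I$ into $Z_I$. Disjoint faces have disjoint images, contrary to the topological Radon theorem \cite{bb}.
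\end{proof}

We also need Haussler's packing theorem.

\begin{theorem}[\cite{haussler}]\label{haussler}
Consider a set system of VC-dimension at most $v$ on a finite probability space, and let $0<\eta\leq1$. A subfamily in which all symmetric differences have measure at least $\eta$ has at most $e(v+1)(2e/\eta)^v$ members.
\end{theorem}

The next lemma is in the spirit of the low-crossing structures of Chazelle and Welzl \cite{cw}.

\begin{lemma}\label{partition}
Let $1/\varepsilon\geq100$ be an integer, let $r=\varepsilon^{-5d}$, and let $U\subset P$ be nonempty, of size divisible by $r$. There is a random partition of $U$ into $r$ equal parts with the following property. If $B$ is a uniformly chosen part and $y,y'$ are independent uniform points of $B$, then for every hyperplane $h$,
$$\Prob\big(h(y)<0,\ h(y')\geq 0\big)\leq\varepsilon .$$
\end{lemma}

\begin{proof}
By the minimax theorem, we may fix a probability distribution on hyperplanes and look for one partition that satisfies the inequality for a random $h$. Define the distance of two points as the probability that exactly one of them is below $h$. Take a maximal $(\varepsilon/4)$-separated subset of $U$. By Lemma~\ref{vc} and Theorem~\ref{haussler}, it splits $U$ into
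$$s\leq e(d+3)(8e/\varepsilon)^{d+2}\leq\varepsilon r/2$$
classes of diameter at most $\varepsilon/2$. Cut each class into parts of size $|U|/r$. The points left over fill at most $s$ further parts. The probability in question is then at most $\varepsilon/2+s/r\leq\varepsilon$.
\end{proof}

Next we find many hyperplanes through a point that are far from each other. The growth argument in the proof is Papasoglu's \cite{papasoglu}, in the discrete form given by Avvakumov and Karasev \cite{ak}.

\begin{lemma}\label{packing}
Give the points nonnegative weights with total $m$, so that every hyperplane contains weight at most $1$. Let $j$ and $R$ be positive integers with $m\geq 8jR$. Then for every point $a$ there are $\binom{R}{d-1}$ hyperplanes, each containing $a$ and no other point, any two of which differ on a set of weight at least $j$.
\end{lemma}

\begin{proof}
Consider only hyperplanes that contain $a$ and no other point. The distance between two of them is the weight of the set on which they differ. Thus $h$ and $-h$ are at distance at least $m-1>6jR$, and hyperplanes whose closed cells meet are at distance at most $1$. Let $\HH=-\HH$ be a maximal symmetric family with pairwise distances at least $j$. Every hyperplane under consideration is at distance less than $j$ from a member of $\HH$.

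Form a graph on $\HH$ by joining members at distance at most $3j$. Every path from $h$ to $-h$ has more than $2R$ edges. Call a symmetric set $A\subset\HH$ \emph{trivial} if no path inside $A$ joins a member to its negative.

We claim that $\HH$ is not a union of $d-1$ trivial sets. Suppose it is. From the $i$th set choose one component out of each antipodal pair of components. Let $Z_i$ be the union of the closed cells of all hyperplanes at distance less than $j$ from the chosen components. Since $2j+1\leq 3j$, we have $Z_i\cap(-Z_i)=\emptyset$, and the sets $\pm Z_i$ cover the pseudosphere of $a$. Discard the empty $Z_i$. Then the map with coordinates $\mathrm{dist}(z,-Z_i)-\mathrm{dist}(z,Z_i)$, in the Euclidean metric, is an odd map without zeros from a $(d-1)$-sphere to $\R^{d-1}$ or a smaller space. This contradicts the Borsuk--Ulam theorem, which holds for every free involution of a sphere.

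Put $A_0=\HH$. For $i=1,\ldots,d-1$, let $A_i\subset A_{i-1}$ be a smallest symmetric set such that $A_{i-1}\setminus A_i$ is trivial. By the claim, $A_{d-1}$ has a member $g$. Let $D(\rho)$ be the ball of radius $\rho$ about $g$ in the graph, and put $b_i(\rho)=|A_i\cap D(\rho)|$.

Fix $i\geq1$ and $0\leq \rho<R$, so that $D(\rho+1)$ is disjoint from its negative. Remove $\pm D(\rho)$ from $A_i$, and add the members of $A_{i-1}$ in $\pm(D(\rho+1)\setminus D(\rho))$. The complement of the new set in $A_{i-1}$ is trivial, because each of its components lies in $D(\rho)$, in $-D(\rho)$, or in $A_{i-1}\setminus A_i$. By the minimality of $A_i$,
$$b_{i-1}(\rho+1)-b_{i-1}(\rho)\geq b_i(\rho).$$
All the numbers $b_i(\rho)$ are at least $1$, so induction on $\rho$ gives $b_i(\rho)\geq\binom{\rho}{d-1-i}$ for $\rho\leq R$. Hence $|\HH|\geq b_0(R)\geq\binom{R}{d-1}$.
\end{proof}

We write $H$ for Shannon entropy and $I$ for mutual information, and refer to \cite{ct} for their basic properties. For $u,v\geq0$, put
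$$F(u,v)=u\log\frac{u+v}{u}+v\log\frac{u+v}{v},$$
where terms with coefficient $0$ vanish. This function is homogeneous of degree one, nondecreasing in each variable, and at least as large as both $2\min(u,v)$ and $4uv/(u+v)$. For a pair of random bits $(c,\sigma)$, write
$$\alpha=\Prob(c=\sigma=0),\quad \beta=\Prob(c=\sigma=1),\quad \alpha'=\Prob(c=1,\sigma=0),\quad\beta'=\Prob(c=0,\sigma=1),$$
and define
$$G=F(\alpha,\beta),\qquad G'=F(\alpha',\beta'),\qquad J=\alpha\log\frac{\alpha+\beta'}{\alpha}+\beta\log\frac{\beta+\alpha'}{\beta},\qquad\kappa=1-H(c\mid\sigma).$$

\begin{lemma}\label{bits}
For every pair of random bits,
$$\textup{(a)}\quad H(\sigma)\leq 13\big(G+G'+1-H(c)\big),\qquad\qquad\textup{(b)}\quad J\leq G+3\sqrt{G\kappa}+6\kappa .$$
\end{lemma}

\begin{proof}
(a) If a value of $c$ has probability less than $1/3$, then $1-H(c)>1/13$ and we are done. So assume that $\alpha+\beta'$ and $\beta+\alpha'$ are at least $1/3$. By flipping both bits, we may assume that $q=\beta+\beta'\leq1/2$. If $q\leq1/6$, then $\alpha,\alpha'\geq1/6$, and so
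$$G+G'\geq F(1/6,q/2)\geq F(1-q,q)/6=H(\sigma)/6.$$
If $q>1/6$, then $\min(\alpha,\beta)+\min(\alpha',\beta')$ is the probability of a value of $c$ or of $\sigma$. It is therefore at least $1/6$, and $G+G'\geq1/3$.

(b) We may assume that $\alpha+\beta>0$. Since $\ln z\leq z-1$,
$$J-G=\alpha\log\frac{\alpha+\beta'}{\alpha+\beta}+\beta\log\frac{\beta+\alpha'}{\alpha+\beta}\leq\frac{1}{\ln2}\cdot\frac{\alpha|\beta'-\beta|+\beta|\alpha'-\alpha|}{\alpha+\beta}.$$
Pinsker's inequality gives $(\beta'-\beta)^2\leq2\kappa(\beta+\beta')\leq 2\kappa(2\beta+|\beta'-\beta|)$, whence $|\beta'-\beta|\leq2\sqrt{\beta\kappa}+2\kappa$. Therefore
$$\frac{\alpha|\beta'-\beta|}{\alpha+\beta}\leq2\sqrt{\frac{\alpha\beta\kappa}{\alpha+\beta}}+2\kappa\leq\sqrt{G\kappa}+2\kappa.$$
The other term is symmetric, and $2/\ln 2<3$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Put $L=\log(2dx)\geq2$. Let $C_1$ be a large absolute constant, and set
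$$k=\lceil C_1x\rceil,\quad M=k^{d-1},\quad j=\lceil4L^2\log M\rceil,\quad m=8j(d-1)k,\quad\varepsilon=m^{-8d},\quad r=\varepsilon^{-5d}.$$
Then $m\geq\max(32,d+1)$ and $n\leq m^{d-1}$. Also $m=O(d^2xL^3)$ and $\log m=O(L)$, so $\log(r^m)=O(d^4xL^4)$. It is thus enough to reach a contradiction from the assumption that $|P|\geq\ell r^m$ and no $n$ points are in convex position.

We follow a random point down a chain of nested sets, and hide a random hyperplane through it. An observer sees the chain and is occasionally shown a neighboring set that lies almost entirely below the hyperplane. Lemma~\ref{prune} bounds how uncertain the observer can be about which of two such neighbors the chain enters. We will show that this uncertainty is nearly as large as the information the observer gains about the hyperplane, which is about $\log M$.

\medskip

\noindent\emph{The random experiment.} For each nonempty $U\subset P$ of size divisible by $r$, fix a random partition as in Lemma~\ref{partition}. A \emph{random block} of $U$ is a pair $(B,y)$, where $B$ is a uniformly chosen part of this random partition and $y$ is a uniform point of $B$. Note that $y$ is uniform in $U$.

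Fix $U_0\subset P$ of size $\ell r^m$. For $t=1,\ldots,m$, draw two independent random blocks
$$X_t=(U_t,x_t),\qquad Y_t=(B_t,y_t)$$
of $U_{t-1}$. Let $a$ be a uniform point of $U_m$, and put $\Gamma=(X_1,\ldots,X_m,a)$.

Give each point $y$ the weight $\sum_{t:\,y\in U_{t-1}}1/|U_{t-1}|$. The total weight is $m$, and any $\ell$ points have weight at most $\sum_{i\geq1}r^{-i}\leq1$. Apply Lemma~\ref{packing} with $R=(d-1)k$, noting that $\binom{R}{d-1}\geq M$. We obtain a family $\HH(\Gamma)$ of exactly $M$ hyperplanes, each containing $a$ and no other point, such that for distinct $g,g'\in\HH(\Gamma)$,
\begin{equation}\label{far}
\sum_{t=1}^m\Prob\big(g(y_t)\neq g'(y_t)\mid\Gamma\big)\geq j .
\end{equation}
Choose $h\in\HH(\Gamma)$ uniformly. Given $\Gamma$, the variables $h,Y_1,\ldots,Y_m$ are independent.

Let $c_1,\ldots,c_m$ be fair bits, independent of each other and of everything so far. Put $V_t=(X_t,Y_t)$ if $c_t=0$, and $V_t=(Y_t,X_t)$ if $c_t=1$. Given $(V_i,c_i)_{i<t}$, the pair $V_t$ consists of two independent random blocks of $U_{t-1}$. The bit $c_t$ is independent of this pair and says which block the chain enters. Define
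$$\sigma_t=\begin{cases}c_t&\text{if }h(y_t)<0,\\ 1-c_t&\text{otherwise.}\end{cases}$$
One should think of $\sigma_t$ as naming the higher of the two blocks. Finally, let $\xi_1,\ldots,\xi_m$ be further independent bits, each equal to $1$ with probability $\theta$. We will use three values of $\theta$.

A \emph{report} at level $t$ is a function $O_t$ of $(V_t,c_t,\sigma_t,\xi_t)$ that determines $U_t$. Having chosen reports, we call $S_t=(O_1,\ldots,O_t)$ the \emph{state}. We write $G_t,G'_t,J_t,\kappa_t$ for the quantities of Lemma~\ref{bits}, computed for the conditional distribution of $(c_t,\sigma_t)$ given $(S_{t-1},V_t)$.

\begin{lemma}\label{prune}
Fix $s\in\{0,1\}$, and call level $t$ \emph{marked} if $\xi_t=1$ and $c_t+\sigma_t\equiv s\pmod 2$. Suppose that $O_t$ determines whether $t$ is marked and, if it is, also determines $V_t$ and $c_t$. Then
$$\theta\sum_t\E G_t\leq\log(4n)\quad\text{if }s=0,\qquad\qquad\theta\sum_t\E G'_t\leq\log(4n)\quad\text{if }s=1.$$
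\end{lemma}

\begin{proof}
Put $g=(-1)^sh$. Then $g(a)=0$, and $g(y_t)\leq0$ at every marked level. The \emph{twin} $\bar o$ of a marked report $o$ is the marked report with the same $V_t$ and the opposite $c_t$. In the twin, the chain enters $B_t$ instead of $U_t$. Define
$$W=\prod_{t\text{ marked}}\frac{\Prob(O_t\mid S_{t-1})+\Prob(\bar O_t\mid S_{t-1})}{\Prob(O_t\mid S_{t-1})}.$$
This is a function of $S_m$, each factor is at least $1$, and the quantity to be bounded is $\E\log W$. Set $\Lambda=2m^{d+1}$ and $K=m^{2d+4}$.

We first discard some unlikely outcomes. Let $\Phi_t=(V_i,c_i,\xi_i)_{i\leq t}$. Given $\Phi_t$, the point $a$ is uniform in $U_t$. By Lemma~\ref{vc} and the Sauer--Shelah lemma, the sequence $(\sigma_1,\ldots,\sigma_t)$ has at most $(m+1)^{d+1}$ possible values given $\Phi_t$. Call an outcome \emph{typical at $t$} if the value that occurs has conditional probability at least $1/K$. Since $S_t$ is a function of $\Phi_t$ and $(\sigma_1,\ldots,\sigma_t)$, for every $A\subset U_t$ we have
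\begin{equation}\label{density}
\Prob(a\in A\text{ and the outcome is typical at }t\mid S_t)\leq K|A|/|U_t| .
\end{equation}
Let $A_t=\{y\in B_t:g(y)\geq0\}$. Call an outcome \emph{good} if it is typical at every $t$ and
\begin{equation}\label{clean}
\sum_{t:\,g(y_t)\leq0}\frac{|A_t|}{|B_t|}\leq\frac1{2\Lambda K}.
\end{equation}
Given $\Gamma$ and $h$, the probability that $g(y_t)=0$ is at most $\ell/|U_{t-1}|\leq\varepsilon$. Together with Lemma~\ref{partition}, this shows that the sum in \eqref{clean} has expectation at most $2m\varepsilon$. Hence the probability that an outcome is not good is at most
$$\frac{m(m+1)^{d+1}}{K}+4m\varepsilon\Lambda K\leq\frac1{2\Lambda}+\frac1{2\Lambda}=\frac1\Lambda .$$

Now grow a random tree of states, starting from the empty state. At a node $S$ of depth $t-1$, draw a report $o$ from the distribution of $O_t$ given $S_{t-1}=S$, and make $(S,o)$ a child. If $o$ is marked and $\bar o$ has positive conditional probability, make $(S,\bar o)$ a second child. Different nodes use independent draws. A possible final state $S$ becomes a leaf with probability $\Prob(S_m=S)W(S)$. There are at most $2^m$ leaves, so $\E W\leq2^m$.

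At each leaf $S$, independently draw an outcome of the whole experiment conditioned on $S_m=S$. This gives the leaf its own point $a$ and hyperplane $g$. If the outcome is good, \emph{retain} the leaf with probability $\min(1,\Lambda/W(S))$. The expected number of retained leaves is
$$\E\big[\min(W,\Lambda)\mathbf 1_{\rm good}\big]\geq\E\min(W,\Lambda)-1 .$$

Condition on a particular leaf being present and retained, and on its outcome. Every other leaf descends from the twin at one of its marked levels. The subtrees rooted at these twins are not affected by the conditioning. Consider the twin $S'$ at level $t$, and let $W_{>t}\leq W$ be the product of the factors of $W$ at later levels. The expected number of retained leaves descending from $S'$ whose point lies in the fixed set $A_t$ is
$$\E\big[W_{>t}\min(1,\Lambda/W)\mathbf 1_{\rm good}\mathbf 1_{a\in A_t}\,\big|\,S_t=S'\big]\leq\Lambda K|A_t|/|B_t| ,$$
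by \eqref{density}. So by \eqref{clean}, with probability at least $1/2$ the points of all other retained leaves are below the hyperplane of our leaf.

The retained leaves with this property have distinct points, and these points are in convex position. There are therefore at most $n-1$ such leaves, and it follows that $\E\min(W,\Lambda)\leq2n$. In particular, $\delta=\Prob(W>\Lambda)\leq m^{-2}$. Two applications of Jensen's inequality give
$$\E\log W\leq\E\log\min(W,\Lambda)+\E\big[\mathbf 1_{W>\Lambda}\log W\big]\leq\log(2n)+\delta\log(2^m/\delta)\leq\log(4n).\qedhere$$
\end{proof}

The hyperplane $h$ depends on the whole chain, so knowing which block is higher could help to predict which block the chain enters. The next lemma limits this effect. Put $T_t=\big((V_i,c_i,\sigma_i)_{i<t},V_t\big)$.

\begin{lemma}\label{predict}
$\displaystyle\sum_{t=1}^m\big(1-H(c_t\mid T_t,\sigma_t)\big)\leq1352\log(4n)$.
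\end{lemma}

\begin{proof}
Use the reports $O_t=(V_t,\xi_t,\xi_t\sigma_t,c_t)$, and put $Z(\theta)=\sum_tH(\sigma_t\mid S_{t-1},V_t)$. We begin with a chain rule computation of a kind familiar from directed information \cite{massey}. The state $S_m$ determines $(V_t,c_t,\xi_t)_{t\leq m}$, so
$$H(S_m)\geq\sum_t\big(H(V_t\mid U_{t-1})+H(\xi_t)+1\big).$$
Revealing the four entries of each report in order, we also get
$$H(S_m)\leq\sum_t\big(H(V_t\mid U_{t-1})+H(\xi_t)+\theta H(\sigma_t\mid S_{t-1},V_t)+H(c_t\mid S_{t-1},V_t,\xi_t,\xi_t\sigma_t)\big).$$
Hence
\begin{equation}\label{chain}
\sum_t\big(1-H(c_t\mid S_{t-1},V_t,\xi_t,\xi_t\sigma_t)\big)\leq\theta Z(\theta).
\end{equation}
Dropping conditions only decreases the left side, so $\sum_t(1-H(c_t\mid S_{t-1},V_t))\leq\theta Z(\theta)$ as well. Lemma~\ref{prune} applies to these reports for both values of $s$. By Lemma~\ref{bits}(a),
$$Z(\theta)\leq13\left(\frac{2\log(4n)}{\theta}+\theta Z(\theta)\right).$$
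For $\theta=1/26$ this gives $Z(1/26)\leq1352\log(4n)$.

For any $\theta$, the pair $(S_{t-1},V_t)$ is a function of $T_t$ and of the independent bits $\xi_i$. For $\theta=1$ it is equivalent to $T_t$. Therefore $Z(1)\leq Z(1/26)$, and the lemma is \eqref{chain} for $\theta=1$.
\end{proof}

For the rest of the proof, let $\theta=L^{-2}\leq1/4$ and use the reports
$$O_t=\begin{cases}(V_t,c_t)&\text{if }\xi_t=1\text{ and }h(y_t)<0,\\ X_t&\text{otherwise.}\end{cases}$$
Lemma~\ref{prune} with $s=0$ gives $\theta\sum_t\E G_t\leq\log(4n)$. Again $(S_{t-1},V_t)$ is a function of $T_t$ and the bits $\xi_i$, so Lemma~\ref{predict} gives $\sum_t\E\kappa_t\leq1352\log(4n)$. By Lemma~\ref{bits}(b) and the Cauchy--Schwarz inequality,
\begin{equation}\label{upper}
\theta\sum_t\E J_t\leq\big(1+O(\sqrt\theta)\big)\log(4n).
\end{equation}
Here and below, the implied constants do not depend on $C_1$.

We next compare the left side of \eqref{upper} with the information that the reports carry about $h$. For a fixed point $y$, let $\psi_t(y)=\Prob(h(y)<0\mid S_{t-1},X_t)$. Given $(S_{t-1},X_t)$, the pair $(Y_t,c_t)$ is independent of $h$. So the definition of $J_t$ gives
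$$\E J_t=\E\left[\mathbf 1_{h(y_t)<0}\log\frac1{\psi_t(y_t)}\right]=\E\left[\psi_t(y_t)\log\frac1{\psi_t(y_t)}\right].$$
Let $\varphi_t$ be the fraction of $U_{t-1}$ that is below $h$, and let $\bar\varphi_t=\E[\varphi_t\mid S_{t-1},X_t]$. Given $(\Gamma,h)$, the reports are independent. Separating marked from unmarked reports, we obtain
$$I\big(O_t;(\Gamma,h)\mid S_{t-1},X_t\big)=\theta\,\E J_t+\E\left[(1-\theta\varphi_t)\log\frac{1-\theta\varphi_t}{1-\theta\bar\varphi_t}\right].$$
Since $\ln z\leq z-1$ and $\theta\leq1/4$, the last term is at most $2\theta^2\E(\varphi_t-\bar\varphi_t)^2$. The variance of an average is at most the average of the variances, so
$$\E(\varphi_t-\bar\varphi_t)^2\leq\E\big[\psi_t(y_t)(1-\psi_t(y_t))\big]\leq\E J_t .$$
As $H(O_t\mid S_{t-1},X_t)\geq H(O_t\mid S_{t-1},\Gamma)$, summing over $t$ yields
\begin{equation}\label{middle}
I(h;S_m\mid\Gamma)\leq\sum_tI\big(O_t;(\Gamma,h)\mid S_{t-1},X_t\big)\leq(1+2\theta)\,\theta\sum_t\E J_t .
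\end{equation}

On the other hand, $h$ can almost always be recovered from $\Gamma$ and $S_m$. Fix $\Gamma$ and distinct $g,g'\in\HH(\Gamma)$. Let $f$, $f'$ and $f''$ be the fractions of $U_{t-1}$ below $g$, below $g'$, and below both. The distributions of $O_t$ for $h=g$ and for $h=g'$ have Bhattacharyya coefficient
$$\theta f''+\sqrt{(1-\theta f)(1-\theta f')}\leq1-\frac\theta2(f+f'-2f'')=1-\frac\theta2\,\Prob\big(g(y_t)\neq g'(y_t)\mid\Gamma\big).$$
By \eqref{far}, the product of these coefficients is at most $e^{-\theta j/2}\leq M^{-2}$. This product bounds the probability that $g'$ is at least as likely as $g$ when $h=g$. So the maximum likelihood guess of $h$ fails with probability at most $1/M$, and Fano's inequality gives
\begin{equation}\label{lower}
I(h;S_m\mid\Gamma)\geq\log M-2 .
\end{equation}

Combine \eqref{upper}, \eqref{middle} and \eqref{lower}. Since $\sqrt\theta\,\log(4n)=\log(4n)/L\leq d$, we obtain
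$$\log M\leq\log n+O(d).$$
But $\log M\geq\log n+(d-1)\log C_1$, which is a contradiction if $C_1$ is large enough. This proves Theorem~\ref{main}.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
(a) The upper bound is Theorem~\ref{main}. For the lower bound, take $ES_d(\lceil n/2\rceil)-1$ points in general position with no $\lceil n/2\rceil$ in convex position, and replace each by $\lfloor\ell/d\rfloor$ points on a very short segment. A hyperplane meets at most $d$ segments, so it contains at most $\ell$ points. A subset in convex position meets fewer than $\lceil n/2\rceil$ segments and has at most two points on each, so it has fewer than $n$ points. Now apply \eqref{kvbound}.

(b) The lower bound follows from \eqref{kvbound} and $ES_d(n)\geq n$. If $d-1\leq\log n$, the upper bound is Theorem~\ref{main} with $\ell=d$. For larger $d$, project to dimension $\lfloor\log n\rfloor+1$.
\end{proof}

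\section{Concluding remarks}

Of the four logarithmic factors in Theorem~\ref{main}, one is spent on the partitions of Lemma~\ref{partition}, one on recovering $h$ exactly, and two on the small rate $\theta$ needed in \eqref{upper}. We do not know whether all four can be removed, as F\"uredi's conjecture predicts for point sets, or whether oriented matroids and point sets have the same Erd\H os--Szekeres numbers.

For $d\geq\log n$, the theorem gives $ES_d(n)\leq2^{O((\log n\log\log n)^4)}$. It would be interesting to decide whether $ES_d(n)$ is polynomial in $n$ in this range.

\end{document}
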